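\documentclass[12pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb,enumitem,hyperref}
\usepackage[margin=2cm]{geometry}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Perf}{\operatorname{Perf}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\et}{\textup{\'et}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Sp}{\mathrm{Sp}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{defi}[theorem]{Definition}

\title{The Oka Principle for the Algebraic $K$-Theory\\ of Stein Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that, with finite coefficients, the higher algebraic $K$-groups of the ring of holomorphic functions on a finite dimensional reduced Stein space are the topological $K$-groups of the space. This extends the solution of the Gromov--Vaserstein factorization problem from degree one to all degrees. As a consequence, the stable Friedlander--Milnor conjecture holds for groups of invertible holomorphic matrices. For coefficients of odd order the comparison also holds in symplectic $K$-theory.
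\end{abstract}

\tableofcontents

\section{Introduction}

Gaussian elimination writes every matrix in $\SL_k(\C)$ as a product of elementary matrices. Over a commutative ring $R$, the stable obstruction to such a factorization lies in $K_1(R)$. The relations among the elementary factors are measured by $K_2(R)$, and Quillen's groups $K_n(R)$ continue the sequence. If $R$ is a ring of functions on a space, one hopes to read these groups off from the topology of the space.

For continuous functions, Vaserstein \cite{Va88} showed that null-homotopy is the only obstruction to factorization. Gromov \cite{Gro89} asked about holomorphic functions. For the ring $\OO(X)$ of a finite dimensional reduced Stein space, his question was answered by Ivarsson and Kutzschebauch \cite{IK12} for $\SL_k$, and by Schott \cite{Sch22} for $\Sp_{2k}$. Later work is surveyed in \cite{HK25}. These are theorems about $K_1$, in the way that Grauert's classification of vector bundles \cite{Gra58} is a theorem about $K_0$.

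In higher degrees one has to use finite coefficients, since the groups $K_n(\C)$ have large divisible parts. Suslin \cite{Su84} proved that the algebraic and the topological $K$-theory of $\C$ agree with finite coefficients. Fischer \cite{Fi90} and Prasolov \cite{Pr84} extended this to commutative Banach algebras. The Banach case depends on the fact that elements close to the identity are easy to handle, and this is not available for $\OO(X)$. The difference is already visible in degree one: factorization over a Banach algebra takes a few lines \cite[Lemma 7.1]{Mi71}, while over $\OO(X)$ it is the main theorem of \cite{IK12}. The closest work on $\OO(X)$ itself concerns its \'etale cohomology, and is due to Benoist and Hotchkiss \cite{BH26} and Benoist \cite{Be26}. We know of no earlier comparison theorem for $K_n(\OO(X))$ with $n\geq2$ and arbitrary $X$.

In this article we prove the comparison in all degrees. For $m\geq 2$, let $K_n(R;\Z/m)$ be the $n$-th homotopy group modulo $m$ of the $K$-theory spectrum of $R$. There is an exact sequence
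\begin{equation}\label{eq:uct}
0\to K_n(R)/m\to K_n(R;\Z/m)\to K_{n-1}(R)[m]\to 0,
\end{equation}
where $[m]$ denotes $m$-torsion. Let $K^{-n}(X;\Z/m)$ be representable complex topological $K$-theory. A finitely generated projective $\OO(X)$-module has an underlying topological vector bundle. This gives a natural map of spectra, and hence natural maps
\[
c_X:K_n(\OO(X);\Z/m)\longrightarrow K^{-n}(X;\Z/m).
\]

\begin{theorem}[Oka principle for algebraic $K$-theory]\label{main}
Let $X$ be a finite dimensional reduced Stein space. Then $c_X$ is an isomorphism for all $n\geq1$ and all $m\geq 2$.
\end{theorem}

The first corollary is new already for the ring of entire functions of several variables.

\begin{cor}\label{cor:contractible}
If $X$ is contractible and $n\geq1$, then $K_n(\OO(X))$ is the direct sum of $K_n(\C)$ and a $\mathbb Q$-vector space. In particular, its torsion subgroup is $\mathbb Q/\Z$ for odd $n$ and zero for even $n$.
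\end{cor}

The second is the stable Friedlander--Milnor conjecture for groups of holomorphic matrices.

\begin{cor}\label{cor:homology}
Regard $\GL(\OO(X))=\bigcup_k\GL_k(\OO(X))$ as a discrete group. The natural map from $B\GL(\OO(X))$ to the null-homotopic component of the mapping space $\mathrm{Map}(X,BU)$ is an isomorphism on homology with coefficients in $\Z/m$.
\end{cor}

The third continues the theorem of \cite{Sch22}. We write $K\Sp$ for symplectic $K$-theory.

\begin{cor}\label{cor:symplectic}
For odd $m$ and all $n\geq1$, the natural map $K\Sp_n(\OO(X);\Z/m)\to K\Sp^{-n}(X;\Z/m)$ is an isomorphism. If $X$ is contractible, every central extension of $\Sp(\OO(X))$ by a finite group of odd order splits.
\end{cor}

We do not prove the symplectic statement for even $m$.

\subsection{Strategy of proof}

A Stein space which is embedded in $\C^N$ can be suspended by gluing two copies of $\C^N$ along it. This lowers the degree of a $K$-theory class by one. Repeating the construction, we arrive in degree one, where \cite{IK12} applies. The induction works provided that $\OO(\C^N)$ has the same $K$-theory as $\C$ with finite coefficients, and this is the main difficulty. The obvious contraction of $\C^N$ does not help, since algebraic $K$-theory is not known in advance to be invariant under holomorphic homotopies.

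We treat $\C^N$ in two steps. The first step is algebraic. After adding variables, we show that every reduced class is supported on an analytic set $Z\subset\C^N$ of codimension at least two and of bounded multiplicity.

The second step is analytic. We construct a holomorphic field of directions $v$ such that
\[
\Psi:Z\times\C\to\C^N,\qquad \Psi(x,t)=x+t\,v(x),
\]
is proper and has fibers of bounded length. The set $Z$ is the divisor of the function $t$ on $Z\times \C$. Pushing forward along $\Psi$ therefore kills every class supported on $Z$, as in Quillen's proof of the Gersten conjecture \cite{Qu73}. For transcendental $Z$ no constant direction will do in general. We build $v$ from theta functions, so that it makes an angle with $x$ which is bounded from below.

In Section 2 we state the results of the two steps and deduce the main theorem and its corollaries. Section 3 contains the algebraic step and Section 4 the analytic step.

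\section{The Oka principle for algebraic $K$-theory}

\subsection{Known results}

\begin{theorem}[Degrees zero and one]\label{low}
Let $X$ be a finite dimensional reduced Stein space.
\begin{enumerate}[label=(\roman*)]
\item \textup{\cite{Gra58,Fo67}} Isomorphism classes of finitely generated projective $\OO(X)$-modules correspond bijectively to isomorphism classes of topological vector bundles of bounded rank on $X$. Every continuous map $X\to\GL_k(\C)$ is homotopic to a holomorphic one.
\item \textup{\cite{IK12}} Every null-homotopic holomorphic map $X\to\SL_k(\C)$ is a finite product of elementary matrices over $\OO(X)$.
\end{enumerate}
\end{theorem}

For a finitely generated ideal $J\subset R$, let $\Perf(R\text{ on }J)$ be the category of perfect complexes which are acyclic off $V(J)$. Let $K(R\text{ on }J)$ be its $K$-theory.

\begin{theorem}\label{known}
Let all rings be commutative $\C$-algebras, and let $n\geq1$.
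\begin{enumerate}[label=(\roman*)]
\item \textup{\cite{Su84}} Theorem \ref{main} holds if $X$ is a point.
\item \textup{\cite{Ga92,Ga94}} If $(R,I)$ is a henselian pair, then $R\to R/I$ induces isomorphisms on $K_n(-;\Z/m)$ and on $H^*_{\et}(-,\Z/m)$.
\item \textup{\cite{We81}} A cartesian square of surjective ring homomorphisms gives a Mayer--Vietoris sequence for $K_*(-;\Z/m)$.
\item \textup{\cite{TT90,Th97}} A class in $K_n(R;\Z/m)$ which vanishes on $\Spec R\setminus V(J)$ comes from $K_n(R\text{ on }J;\Z/m)$. The Koszul complex of a finite set of generators of $J$ generates $\Perf(R\text{ on }J)$ as a thick subcategory.
\end{enumerate}
\end{theorem}

We also use that a Stein space of dimension $d$ has the homotopy type of a CW complex of dimension at most $d$ \cite{Ha83}. If a base point is given, a class is called \emph{reduced} if it vanishes at that point. The reduced classes form a direct summand, denoted by $\tilde K$.

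\subsection{The case of affine space}

\begin{defi}
Let $N\geq3$. An ideal $J=(f_1,\dots,f_s)\subset\OO(\C^N)$ is \emph{admissible} if its zero set $Z\subset \C^N$ has dimension at most $N-2$, and if there is a number $\mu$ such that $f_1$ vanishes to order at most $\mu$ at every point.
\end{defi}

The following two theorems are proved in Sections 3 and 4.

\begin{theorem}[Support theorem]\label{support}
Let $\ell$ be a prime, $n\geq1$ and $\xi\in\tilde K_n(\OO(\C^{N_0});\Z/\ell)$. There are $N\geq N_0$ and an admissible ideal $J\subset\OO(\C^N)$ such that the pullback of $\xi$ under the projection $\C^N\to\C^{N_0}$ vanishes on $\Spec\OO(\C^N)\setminus V(J)$.
\end{theorem}

\begin{theorem}[Vanishing theorem]\label{vanishing}
If $J$ is admissible, then $K(\OO(\C^N)\text{ on }J)\to K(\OO(\C^N))$ is null-homotopic.
\end{theorem}

\begin{cor}\label{affine}
We have $\tilde K_n(\OO(\C^{N});\Z/m)=0$ for all $N$, all $m$ and all $n\geq1$.
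\end{cor}

\begin{proof}
By the long exact coefficient sequences we may assume that $m$ is prime. By the two theorems and Theorem \ref{known}(iv), a reduced class pulls back to zero under some linear projection. This projection has a section, so the class is zero.
\end{proof}

\subsection{Proof of the main theorem}

We use induction on $n$, for all $X$ at once.

Let $n=1$. By Theorem \ref{low}(i), the map $K_0(\OO(X))\to K^0(X)$ is injective. Its cokernel is the group of locally constant integer valued functions modulo the bounded ones, which is torsion free. So the map is bijective on $m$-torsion. By Theorem \ref{low}, the map $K_1(\OO(X))\to K^{-1}(X)$ is surjective with kernel $\exp\OO(X)$. This kernel is divisible, so the map is bijective modulo $m$. The claim follows from \eqref{eq:uct}.

Let $n\geq2$, and assume first that $X$ is a nonempty closed analytic subset of $\C^N$. Let $D$ be the space obtained by gluing two copies of $\C^N$ along $X$. Locally, $D$ is the union of the graphs of $0$ and of $g$, where the components of $g$ generate the ideal of $X$. It is a reduced Stein space of dimension $N$, and
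\[
\OO(D)=\OO(\C^N)\times_{\OO(X)}\OO(\C^N).
\]
The restriction $\OO(\C^N)\to\OO(X)$ is surjective. Fix a base point in $X$. The Mayer--Vietoris sequences give a commutative diagram
\[
\begin{array}{ccc}
\tilde K_n(\OO(X);\Z/m)&\xrightarrow{\ \partial\ }&\tilde K_{n-1}(\OO(D);\Z/m)\\[2pt]
\downarrow&&\downarrow\\[2pt]
\tilde K^{-n}(X;\Z/m)&\xrightarrow{\ \partial\ }&\tilde K^{-n+1}(D;\Z/m).
\end{array}
\]
The upper map is bijective by Corollary \ref{affine}, and the lower map is bijective because $\C^N$ is contractible. The right map is bijective by the induction hypothesis. Hence so is the left map. Theorem \ref{known}(i) takes care of the summand belonging to the base point.

For general $X$, choose a proper injective holomorphic map $\iota:X\to\C^k$ \cite{Na60}. For a finite family $h$ in $\OO(X)$, let $X_h$ be the image of $(\iota,h)$. It is a closed analytic subset of a Euclidean space, and it is homeomorphic to $X$. The ring $\OO(X)$ is the filtered union of the rings $\OO(X_h)$. Since $K$-theory commutes with filtered colimits, the theorem for the spaces $X_h$ implies the theorem for $X$. \qed

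\subsection{Proof of the corollaries}

If $X$ is contractible, then $\tilde K_n(\OO(X);\Z/m)=0$ for all $m$ and all $n\geq1$. By \eqref{eq:uct}, the groups $\tilde K_n(\OO(X))$ are uniquely divisible. The torsion of $K_n(\C)$ is computed in \cite{Su84}. This proves Corollary \ref{cor:contractible}.

The map $B\GL(\OO(X))^+\to\mathrm{Map}(X,BU)_0$ is a map of connected infinite loop spaces. It is bijective on $\pi_1/m$ by the case $n=1$ above. It is bijective on the higher homotopy groups modulo $m$ by Theorem \ref{main}. Hence it is an isomorphism on homology modulo $m$, which is Corollary \ref{cor:homology}.

Let $V$ be a symplectic module over a $\C$-algebra, or a complex symplectic vector bundle. The orthogonal sum $V\perp V$ has the complementary Lagrangians $\{(u,\pm iu)\}$. So it is naturally isomorphic to the hyperbolic module on $V$. It follows that the composite $K\Sp\to K\to K\Sp$ of the forgetful and the hyperbolic map is multiplication by $2$, in both the algebraic and the topological theory. For odd $m$, the symplectic comparison map is therefore a retract of $c_X$, and so it is bijective.

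If $X$ is contractible, then $\Sp(\OO(X))$ is generated by elementary matrices \cite{Sch22}, so it is perfect. Its second homology group is $K\Sp_2(\OO(X))$. This group is divisible by every odd $m$, because $K\Sp^{-2}(X;\Z/m)=0$. Corollary \ref{cor:symplectic} follows. \qed

\section{The support theorem}

In this section $R=\OO(\C^{N_0})$, and we may assume $N_0\geq3$.

\subsection{\'Etale cohomology of the ring of entire functions}

\begin{prop}\label{etale}
We have $H^q_{\et}(\Spec R,\Z/\ell)=0$ for $q>0$.
\end{prop}

We claim no novelty for this proposition. The comparison of \'etale and singular cohomology in Stein geometry, and the method of killing classes on finite covers, are due to Benoist \cite{Be24,Be26}. We include a proof of the case that we need.

Consider $R$-algebras $B$ which are finitely presented as $R$-modules. Such an algebra defines a Stein space $X_B$, possibly non-reduced, which is finite over $\C^{N_0}$ and closed in some Euclidean space. Cartan's Theorem B gives $\OO(X_B)=B$. By a \emph{cover} we mean a surjective morphism $\Spec B'\to\Spec B$ of such algebras.

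Bhatt \cite[Theorem 1.1]{Bh12} proved that on a scheme of finite type over $\C$, every \'etale cohomology class of positive degree with coefficients in $\Z/\ell$ is killed by a finite surjective morphism. A class on $\Spec B$ comes from a finitely generated subalgebra of $B$. So \'etale classes of positive degree are killed by covers.

\begin{lemma}\label{kill}
For $q>0$, every class $a\in H^q(X_B,\Z/\ell)$ is killed by a cover.
\end{lemma}

\begin{proof}
We use descending induction on $q$, for all $B$ and all $\ell$ at once. There is nothing to prove for $q>N_0$. By d\'evissage, the induction hypothesis holds for all finite coefficient groups.

We shall find a smooth quasi-affine variety $V$ and a class $u\in H^q(V,\Z/\ell)$ such that, after passing to a cover, $a$ is the pullback of $u$ under a continuous map $X_B\to V$. The variety $V$ will be either homogeneous, or the complement of an algebraic set of codimension at least two in affine space. This suffices. Indeed, the map extends to a Stein neighborhood of $X_B$ in its Euclidean space. There it is homotopic to a holomorphic map, by the Oka principle of Grauert and Gromov \cite[Chapter 5]{For17}. We obtain a morphism $\Spec B\to V$. So $a$ comes from an \'etale class, which is killed by a cover.

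For $q=1$ take $V=(\C^k\setminus\{0\})/\mu_\ell$ with $k$ large.

Let $q\geq2$, and let $M_q$ be the simply connected Moore space whose only reduced homology group is $\Z/\ell$ in degree $q$. Its homotopy groups are finite. The obstructions to lifting $a:X_B\to K(\Z/\ell,q)$ to $M_q$ therefore have finite coefficients and degree greater than $q$. By the induction hypothesis, they are removed by finitely many successive covers. It remains to find a map $M_q\to V$ which is surjective on $H^q(-,\Z/\ell)$.

For $q=2$ take $V=\SL_k/\mathrm{PGL}_\ell$, using a faithful representation of $\mathrm{PGL}_\ell$. For $q=3$ take $V=\SL_{2\ell}/\SL_2$, using the diagonal embedding. In both cases $V$ is $(q-1)$-connected and $\pi_q(V)=\Z/\ell$.

For $q\geq4$ let $U=\{xy\neq z^\ell\}\subset\C^3$. The removed surface is the cone over a lens space. By Alexander duality, the reduced homology of $U$ consists of $H_1=\Z$ and $H_2=\Z/\ell$. The function $xy-z^\ell:U\to\C^*$ has a section, so the suspension of $U$ is $\Sigma U\simeq S^2\vee M_3$. Let $U'\subset\C^k$ be either $U$ or $U\times\C^*$, and for $j\geq1$ put
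\[
V=\C^{k+j}\setminus\big((\C^k\setminus U')\times\{0\}\big)\simeq U'*S^{2j-1}\simeq\Sigma^{2j}U'.
\]
The removed set has codimension $j+1$. If $U'=U$, then $M_{2j+2}$ is a retract of $V$ up to homotopy. If $U'=U\times\C^*$, the same is true of $\Sigma^{2j+1}U$, and hence of $M_{2j+3}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{etale}]
Let $C(B)$ be the cone of the comparison map
\[
R\Gamma_{\et}(\Spec B,\Z/\ell)\to R\Gamma(X_B,\Z/\ell).
\]
This map is bijective on $H^0$, since $\OO(X_B)=B$. On both sides, classes of positive degree are killed by covers. Hence $C(B)$ has no cohomology in negative degrees, and each of its cohomology classes is killed by a cover.

Suppose that $q$ is minimal such that $H^q(C(B))\neq0$ for some $B$. Both cohomology theories satisfy descent for finite surjective maps. By minimality of $q$, the descent spectral sequence shows that $H^q(C(B))\to H^q(C(B'))$ is injective for every cover. This is a contradiction. So $C(R)$ is acyclic, and the proposition follows because $\C^{N_0}$ is contractible.
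\end{proof}

\subsection{Reduction to codimension two}

We recall the motivic filtration \cite{FS02,Le08}. For a smooth variety $Y$, the spectrum $K(Y)/\ell$ has a natural complete decreasing filtration $F^q$, $q\geq0$, with
\[
\pi_n(F^q/F^{q+1})=H^{2q-n}(Y,\Z/\ell(q)).
\]
We need two properties of these motivic cohomology groups.
\begin{enumerate}[label=(\alph*)]
\item The map $H^p(Y,\Z/\ell(q))\to H^p_{\et}(Y,\mu_\ell^{\otimes q})$ is injective for $p\leq q+1$. This is the Beilinson--Lichtenbaum conjecture, proved by Rost and Voevodsky \cite{Vo11}.
\item Every class in $H^p(Y,\Z/\ell(q))$ vanishes off a closed subset of codimension at least $p-q$. In particular the group is zero for $p>q+\dim Y$. This follows from the coniveau spectral sequence, because the motivic cohomology of a field vanishes for $p>q$.
\end{enumerate}

\begin{prop}\label{coniveau}
Let $\xi\in\tilde K_n(R;\Z/\ell)$ with $n\geq1$. There are a connected affine variety $Y$ which is \'etale over $\mathbb A^e$, a holomorphic map $F:\C^{N_0}\to Y$ and a class $\zeta\in K_n(Y;\Z/\ell)$ such that $\xi=F^*\zeta$ and such that $\zeta$ vanishes off a closed subset $W\subset Y$ of codimension at least two.
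\end{prop}

\begin{proof}
Choose a surjection $P\to R$ from a polynomial ring in infinitely many variables. Let $P^h$ be the henselization of $P$ along the kernel. It is a filtered colimit of coordinate rings of connected affine varieties $Y$, each \'etale over an affine space. The origin of $\C^{N_0}$ gives compatible base points on these varieties.

By Theorem \ref{known}(ii), the class $\xi$ comes from a reduced class $\zeta$ on one of the $Y$. By the same theorem and Proposition \ref{etale}, every reduced class in $H^*_{\et}(Y,\Z/\ell)$ dies further along the system.

Suppose that $\zeta$ lifts to a reduced class in $\pi_nF^q$, where $q\leq n+1$. The image of the lift in $H^{2q-n}(Y,\Z/\ell(q))$ dies further along the system by (a), since $2q-n\leq q+1$. After this change of $Y$, the class $\zeta$ lifts to $\pi_nF^{q+1}$. So we may assume that $\zeta$ lifts to $\pi_nF^{n+2}$.

For $q\geq n+2$ we have $(2q-n)-q\geq2$. By (b), we can raise the filtration of $\zeta$ by one at the cost of removing a closed subset of codimension at least two. After finitely many steps the filtration exceeds $n+e$, and then the class is zero.
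\end{proof}

\subsection{Moving the support}

The set $F^{-1}(W)$ may have the wrong dimension, and its multiplicities may be unbounded. We correct both defects with a version of Chow's moving lemma.

\begin{lemma}\label{moving}
Let $Y$, $\zeta$ and $W$ be as in Proposition \ref{coniveau}. There are an affine space $\mathcal Q$ and a closed subset $\mathcal W\subset Y\times\mathcal Q$ such that the pullback of $\zeta$ to $Y\times \mathcal Q$ vanishes off $\mathcal W$, and such that \emph{every} fiber $\mathcal W_a\subset\mathcal Q$, $a\in Y$, has codimension at least two.
\end{lemma}

\begin{proof}
Embed $Y$ in $\mathbb A^k$ as a closed subvariety so that $y_1,\dots,y_e$ are \'etale coordinates. Choose cubic forms $G=(G_1,\dots,G_e)$ which have no common zero on the part at infinity of the projective closure of $Y$. Let $\mathcal A$ be the affine space of $e$-tuples of polynomials of degree at most two, and put
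\[
\mathcal C=\{(h,y)\in\mathcal A\times Y: G(y)+h(y)=0\}.
\]
The projection $\mathcal C\to\mathcal A$ is finite, by the choice of $G$. It is flat, since $\mathcal C$ is smooth of the same dimension as $\mathcal A$. The transfer of $y^*\zeta$ along this projection lies in $K_n(\mathcal A;\Z/\ell)=K_n(\C;\Z/\ell)$. So it is a constant class $\kappa$.

Let $\mathcal Q$ be the space of $e$-tuples of quadratic forms on $\C^k$. For $(a,c)\in Y\times\mathcal Q$ consider the equations
\begin{equation}\label{eq:corr}
y_j-a_j+c_j(y-a)+G_j(y-a)=0,\qquad j=1,\dots,e,
\end{equation}
for $y\in Y$. They define a finite flat scheme over $Y\times\mathcal Q$, which is a base change of $\mathcal C$. The solution $y=a$ is always simple. So this scheme is the disjoint union of the section $y=a$ and a finite flat scheme $\pi:\mathcal C'\to Y\times\mathcal Q$ on which $y\neq a$. Transfers commute with base change, hence
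\[
\kappa=a^*\zeta+\pi_*y^*\zeta .
\]
Let $\mathcal W=\pi(\mathcal C'\cap\{y\in W\})$. Off $\mathcal W$ the last term vanishes, so $a^*\zeta=\kappa$ there.

Fix $a$. For each $y\neq a$, the equations \eqref{eq:corr} are $e$ independent affine conditions on $c$. Therefore $\dim\mathcal W_a\leq\dim\mathcal Q-e+\dim W\leq\dim\mathcal Q-2$. Finally, evaluation at a point $(a,c)\notin\mathcal W$ with $a\notin W$ shows that $\kappa=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{support}]
Put $\C^N=\C^{N_0}\times\mathcal Q$, and let $J$ be generated by the pullback of the ideal of $\mathcal W$ under $F\times\mathrm{id}$. Then the pullback of $\xi$ vanishes off $V(J)$. The zero set of $J$ has codimension at least two in each fiber $\{x\}\times\mathcal Q$, and hence in $\C^N$.

Let $g_1,\dots,g_r$ generate the ideal of $\mathcal W$, and let $b$ exceed their degrees in the variables of $\mathcal Q$. For every $a\in Y$, some $g_i(a,\cdot)$ is not identically zero. If $w$ is one of the coordinates of $\mathcal Q$, then $\sum_iw^{ib}g_i$ restricts to a nonzero polynomial of degree at most $(r+1)b$ on every fiber. Its pullback $f_1\in J$ therefore vanishes to order at most $(r+1)b$ at every point. So $J$ is admissible.
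\end{proof}

\section{Proper families of lines and the vanishing theorem}

We fix an admissible ideal $J=(f_1,\dots,f_s)\subset\OO(\C^N)$ with zero set $Z$, and we write $f=f_1$. For an entire map $v:\C^N\to\C^N$ put
\[
\Psi_v:\C^N\times\C\to\C^N,\qquad\Psi_v(x,t)=x+t\,v(x).
\]
For $z\in Z\times\C$ let
\[
\nu_v(z)=\dim_\C\OO_{\C^{N+1},z}\big/\big(f,\Psi_v-\Psi_v(z)\big).
\]
The main goal of this section is the following theorem.

\begin{theorem}\label{lines}
There are an entire map $v$ and a number $L$ such that $\Psi_v$ is proper on $Z\times\C$ and such that, for every $p\in\C^N$,
\[
\sum_{z\in Z\times\C,\ \Psi_v(z)=p}\nu_v(z)\leq L .
\]
\end{theorem}

\subsection{Notation and choice of coordinates}

The first lemma is classical, and goes back to Grauert.

\begin{lemma}\label{coordinates}
After an affine change of coordinates, $0\notin Z$, and every coordinate projection $\C^N\to\C^{N-2}$ has discrete fibers on $Z$.
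\end{lemma}

\begin{proof}
We first show that, for a local hypersurface $H\subset\C^k$, almost no direction is parallel to a complex line segment in $H$. Normalize the directions $e$ by $e_1=1$. The pairs $(x,e)$ such that $x+se\in H$ for all small $s$ form an analytic set. If its projection to $e$ had positive measure, Sard's theorem would give a local holomorphic section $e\mapsto x(e)$. The Jacobian of $(e,s)\mapsto x(e)+se$ is a polynomial in $s$ with leading coefficient $\pm1$. So $H$ would contain an open set, which is absurd.

Hence the projection along almost every direction is locally finite on $Z$. Its image is a countable union of local analytic sets of dimension at most $N-2$ in $\C^{N-1}$. Applying the argument again, we see that the projection along almost every $2$-plane has countable, and thus discrete, fibers on $Z$. So almost every basis of $\C^N$ will do.
\end{proof}

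We use such coordinates from now on. For $x\in Z$, let $v^\perp(x)$ be the component of $v(x)$ which is orthogonal to $x$. Put
\[
\alpha(v)=|v^\perp|/|v|,
\]
with $\alpha(v)=0$ where $v=0$. If $v(x)\neq0$, the distance from the origin to the line $x+\C v(x)$ is $|x|\,\alpha(v)(x)$. Consequently,
\begin{equation}\label{eq:proper}
\inf_Z\alpha(v)>0\quad\Longrightarrow\quad\Psi_v\text{ is proper on }Z\times\C .
\end{equation}

\subsection{Approximation by theta functions}

Proper maps are often built by pushing in directions orthogonal to the current position, see \cite{Lo85}. Here only one spare dimension is available. We make up for this with rapidly varying sections, in the spirit of \cite{Do96}.

Let $k=N-2$. The torus $\C^k/(\Z+i\Z)^k$ has a very ample line bundle whose sections are entire functions $\vartheta$ with $|\vartheta(w)|e^{-\kappa|w|^2}$ periodic, for some $\kappa>0$. Since $k+1$ generic sections have no common zero, we obtain an entire map
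\[
\theta:\C^k\to\C^{N-1}\setminus\{0\}
\]
such that $|\theta(w)|e^{-\kappa|w|^2}$ is bounded above and below by positive constants. The induced map to $\mathbb P^k$ is periodic.

The set $\{\re w_1=0\}$ covers a compact subtorus of real dimension $2k-1$. Its image in $\mathbb P^k$ therefore misses some point. After a unitary change in $\C^{N-1}$ we may assume that this point is $[e_1]$. So there is $\sigma\in(0,1)$ with
\begin{equation}\label{eq:angle}
\operatorname{dist}\big(\theta(w),\C e_1\big)\geq2\sigma\,|\theta(w)|\qquad\text{if }\re w_1=0 .
\end{equation}

\begin{lemma}\label{theta}
Let $K\subset\C^N$ be compact, and let $g:\C^N\to\C^k$ be an affine map with finite fibers on $K$. Let $U$ be a continuous map from $K$ to the space of $N\times(N-1)$ matrices. For every $\varepsilon>0$ there are $\lambda>0$ and an entire map $V:\C^N\to\C^N$ such that
\[
|V-U\,\theta(\lambda g)|\leq\varepsilon\,|\theta(\lambda g)|\qquad\text{on }K .
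\]
\end{lemma}

\begin{proof}
On each fiber of $g$ in $K$, the map $U$ agrees with a polynomial in $x$. Patch these polynomials with a partition of unity on $g(K)$, and approximate the partition of unity by polynomials in $g$ and $\bar g$. This shows that $U$ is a uniform limit of finite sums $\sum_\beta a_\beta(x)\,\bar g^{\beta}$, where the $a_\beta$ are polynomial matrices. We may assume that $U$ is such a sum.

For fixed $w$, the entire map
\[
u\mapsto\theta(w+u)\exp\Big(-2\kappa\sum_j u_j\bar w_j-\kappa|w|^2\Big)
\]
is bounded by $Ce^{\kappa|u|^2}$, with $C$ independent of $w$. So its derivatives at $u=0$ are bounded independently of $w$. By the Leibniz rule,
\[
\big|\partial^\beta\theta(w)-(2\kappa\bar w)^\beta\theta(w)\big|\leq C_\beta(1+|w|)^{|\beta|-1}|\theta(w)| .
\]
Hence $V=\sum_\beta a_\beta(x)\,(2\kappa\lambda)^{-|\beta|}\,(\partial^\beta\theta)(\lambda g(x))$ has the required property for large $\lambda$.
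\end{proof}

A \emph{box} is a product of $N$ closed rectangles with sides parallel to the real and imaginary axes. It has $2N$ pairs of opposite faces, hence $4N$ faces in all. The next lemma moves one face outwards. Put $c=\sigma/3$.

\begin{lemma}\label{face}
Let $Q\subset Q'$ be boxes with $Q=Q'\cap\{\re\varphi\leq0\}$, where $\varphi=i^ax_j-\rho$ for some $a$, $j$ and $\rho\in\mathbb R$. Let $v$ be entire with $\alpha(v)>0$ on $Z\cap Q$. For every sufficiently small $\delta>0$ and every $\varepsilon>0$, there is an entire map $v'$ such that
\begin{enumerate}[label=(\roman*)]
\item $|v'-v|<\varepsilon$ on $Q'\cap\{\re\varphi\leq-\delta\}$,
\item $\alpha(v')\geq c\,\alpha(v)$ on $Z\cap Q'\cap\{|\re\varphi|<\delta\}$,
\item $\alpha(v')>1/2$ on $Z\cap Q'\cap\{\re\varphi\geq\delta\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $K=Z\cap Q'$ and $K_0=K\cap\{\re\varphi=0\}$. The covering dimension of $K$ is at most $2N-4$. So the map $x/|x|:K\to S^{2N-1}$ is null-homotopic, and it lifts to the unitary group. This gives a continuous unitary frame of the spaces $x^\perp$ over $K$.

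In this frame, $v^\perp/|v^\perp|$ is a map $K_0\to S^{2N-3}$. For the same reason of dimension, it extends to $K$, is null-homotopic, and lifts to the unitary group of $\C^{N-1}$. We obtain continuous isometries $U(x):\C^{N-1}\to x^\perp$, $x\in K$, with
\[
Ue_1=v^\perp/|v^\perp|\qquad\text{on }K_0 .
\]

Let $g$ consist of $g_1=\varphi$ and $N-3$ of the coordinates other than $x_j$. By Lemma \ref{coordinates}, it has finite fibers on $K$. Take $V$ from Lemma \ref{theta}, with a sufficiently small error. Then $\alpha(V)>1/2$ on $K$. By \eqref{eq:angle}, the sine of the angle between the complex lines $\C V^\perp$ and $\C v^\perp$ is greater than $\sigma$ on $K_0$. By continuity, this remains true on $K\cap\{|\re\varphi|<\delta\}$ for small $\delta$, and $v^\perp\neq 0$ there.

Put $v'=v+e^{r\varphi}V$. For large $r$, properties (i) and (iii) hold. On the set in (ii), let $M$ be the larger of $|v^\perp|$ and $|e^{r\varphi}V^\perp|$. Then
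\[
|v'^\perp|\geq\sigma M\qquad\text{and}\qquad|v'|\leq M/\alpha(v)+2M\leq3M/\alpha(v).
\]
This proves (ii).
\end{proof}

\subsection{The length of the fibers}

Define $k_0=0$ and $k_{i+1}=\mu(k_i+2)^N$, and put $L=(N+1)k_N$. Let $K\subset Z$ be compact and $\rho>0$. We say that $v$ is \emph{good on $(K,\rho)$} if it has no zero on $K$ and if, for every $p$, the sum of the numbers $\nu_v(z)$ over all $z\in K\times\{|t|\leq\rho\}$ with $\Psi_v(z)=p$ is at most $L$.

\begin{lemma}\label{good}
Being good on $(K,\rho)$ is preserved under perturbations which are small on a neighborhood of $K$. Every entire map without zeros on $K$ is a locally uniform limit of maps which are good on $(K,\rho)$.
\end{lemma}

\begin{proof}
If $\nu_v(z)$ is finite, it is the multiplicity of an isolated zero of the map $(f,\Psi_v-p):\C^{N+1}\to\C^{N+1}$. So the first statement follows from Rouch\'e's theorem and compactness.

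For the second statement, we replace $v$ by $v+h$, where $h$ is a small generic polynomial map of degree at most $k_N+N$. We bound first the number of points in a fiber, and then their multiplicities.

\emph{The number of points.} Distinct points $(x_i,t_i)$ of one fiber have distinct $x_i$, since $v+h$ has no zero on $K$. At most one of them has $t_i=0$. Suppose that $N+1$ of them have $t_i\neq0$. The equations $(v+h)(x_i)=(p-x_i)/t_i$ are $N(N+1)$ independent affine conditions on $h$. The data $p,x_i,t_i$ depend on at most $N+(N+1)(N-1)<N(N+1)$ parameters. So for almost all $h$, every fiber has at most $N+1$ points over $K$.

\emph{The multiplicities.} We follow Tougeron's method \cite{To72}. Fix $z=(x_0,t_0)\in Z\times\C$, and consider jets of $v$ at $x_0$ with $v(x_0)\neq0$. By Nakayama's lemma, the condition $\nu_v(z)>k$ depends only on the $k$-jet of $v$. It is a rank condition, so it defines a closed algebraic set $B_k(z)$ of $k$-jets, which depends analytically on $z$. We claim that
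\begin{equation}\label{eq:jet}
\text{every $k$-jet is the jet of a germ $v$ with }\nu_v(z)\leq\mu(k+2)^N .
\end{equation}

To prove this, choose affine coordinates with $x_0=0$ and $v_1(0)\neq0$, such that $f$ has order at most $\mu$ along the first and along the second axis. Put $p=\Psi_v(z)$. The first component of the equation $\Psi_v=p$ gives $t=\tau(x):=(p_1-x_1)/v_1(x)$. So $\nu_v(z)$ is the colength of the ideal generated by $f$ and the functions $u_j=x_j-p_j+\tau v_j$, $j\geq2$.

If $t_0\neq0$, then $\tau$ is a unit. Replace $v_j$ by $v_j+b\,x_j^{k+1}$ for $j\geq2$. The ideal is now generated by $f$ and the functions $b^{-1}u_j+\tau x_j^{k+1}$. For $b^{-1}=0$ its colength is at most $\mu(k+1)^{N-1}$. By semicontinuity, the same bound holds for large $b$.

If $t_0=0$, then $p=0$, and the equations $u_j=0$ define a smooth curve $\gamma(x_1)$ parametrized by $x_1$. Put $\tilde\gamma=\gamma+b\,x_1^{k+2}e_2$. For $j\geq2$, add to $v_j$ the function
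\[
\big(\tilde\gamma_j\,v_1(\tilde\gamma)-x_1v_j(\tilde\gamma)\big)/x_1=O(x_1^{k+1}).
\]
This keeps the $k$-jet of $v$ and replaces $\gamma$ by $\tilde\gamma$. Up to a unit, $f(\gamma(x_1)+ye_2)$ is a Weierstrass polynomial in $y$ of degree at most $\mu$. So for generic $b$, the order of $f\circ\tilde\gamma$ is at most $\mu(k+2)$. This proves \eqref{eq:jet}.

The set $B_{k_{i+1}}(z)$ lies in the preimage of $B_{k_i}(z)$ under truncation of jets. By \eqref{eq:jet}, it contains no full fiber of this truncation. Hence its codimension is strictly larger than that of $B_{k_i}(z)$, unless both are empty. It follows that $B_{k_N}(z)$ has codimension at least $N$. Since $\dim(Z\times\C)\leq N-1$, for almost all $h$ we have $\nu_{v+h}(z)\leq k_N$ at all points $z$ over $K$.
\end{proof}

\subsection{Construction of the lines}

\begin{proof}[Proof of Theorem \ref{lines}]
Let $Q_0$ be a box around the origin which does not meet $Z$. Obtain $Q_{j+1}$ from $Q_j$ by moving one face outwards by the distance $1$, going through the $4N$ faces cyclically. Write $Q_j=Q_{j+1}\cap\{\re\varphi_j\leq0\}$ as in Lemma \ref{face}.

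In step $j$ we shall choose an open slab $S_j=\{|\re\varphi_j|<\delta_j\}$ with $\delta_j<1/2$. Slabs which belong to the same one of the $4N$ faces are disjoint. So the number $m_j(x)$ of slabs $S_0,\dots,S_{j-1}$ containing $x$ is at most $4N$. We construct entire maps $v_j$ which are good on $(Z\cap Q_j,j)$ and satisfy
\begin{equation}\label{eq:invariant}
\alpha(v_j)>\tfrac12\,c^{\,m_j}\qquad\text{on }Z\cap Q_j .
\end{equation}

Any $v_0$ will do. Suppose that $v_j$ is given. The right side of \eqref{eq:invariant} is upper semicontinuous. So the inequality holds on a neighborhood of $Z\cap Q_j$ in $Z$, and it is stable under small perturbations of $v_j$. Choose $\delta_j$ so small that it holds on $Z\cap Q_{j+1}\cap S_j$ and that Lemma \ref{face} applies. That lemma gives a map which satisfies \eqref{eq:invariant} for the index $j+1$. By Lemma \ref{good}, a small perturbation $v_{j+1}$ of this map is also good on $(Z\cap Q_{j+1},j+1)$.

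Let $Q_j^{(r)}$ be the set of points of $Q_j$ at distance at least $r$ from the boundary. The difference $v_{j+1}-v_j$ can be made as small as we wish on $Q_j^{(1)}$, and the sets $Q_j^{(2)}$ exhaust $\C^N$. Being good on $(Z\cap Q_j^{(2)},j)$ is stable under perturbations which are small on $Q_j^{(1)}$. So is the inequality $\alpha>c^{4N}/4$ on $Z\cap Q_j^{(2)}$.

If the successive differences are small enough, the maps $v_j$ therefore converge to an entire map $v$ which has both properties for every $j$. Then $\Psi_v$ is proper on $Z\times\C$ by \eqref{eq:proper}, and its fibers satisfy the required bound.
\end{proof}

\subsection{Proof of the vanishing theorem}

Let $\Psi=\Psi_v$ be as in Theorem \ref{lines}. Put $R=\OO(\C^N)$ and $B=\OO(\C^N\times\C)$. There are two ring homomorphisms $R\to B$, namely $\mathrm{pr}^*$ and $\Psi^*$, where $\mathrm{pr}(x,t)=x$. Both become the identity modulo $t$.

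\begin{lemma}\label{perfect}
The Koszul complex of $f_1,\dots,f_s$ over $B$ is perfect as a complex of $R$-modules through $\Psi^*$.
\end{lemma}

\begin{proof}
Let $\mathcal K$ be the corresponding Koszul complex of sheaves on $\C^{N+1}$. Its cohomology is supported on $Z\times\C$, where $\Psi$ is finite. So $\mathcal E=R\Psi_*\mathcal K$ is a bounded complex with coherent cohomology. By Theorem B, the complex in the statement is $R\Gamma(\C^N,\mathcal E)$.

The derived fiber of $\mathcal E$ at $p$ is the direct sum, over the points $z\in Z\times\C$ with $\Psi(z)=p$, of the Koszul complexes of $(f_1,\dots,f_s,\Psi-p)$ at $z$. The sequence $(f_1,\Psi-p)$ is regular at $z$, with quotient of length $\nu_v(z)$. So the total cohomology of the derived fiber has dimension at most $2^{s-1}L$.

Consider any bounded complex on $\C^N$ with coherent cohomology and with derived fibers of bounded dimension. Its top cohomology sheaf, say in degree $b$, has a bounded number of local generators. So it is generated by finitely many global sections \cite{Fo67}. By Theorem B, these sections define a morphism from $\OO^r[-b]$ to the complex. The cone is a complex of the same kind, and its top degree is smaller.

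Apply this repeatedly to $\mathcal E$. After finitely many steps we reach a shift of a single coherent sheaf. After at most $N$ more steps we reach a shift of a vector bundle, by Hilbert's syzygy theorem. The sections of this bundle form a finitely generated projective $R$-module. Hence $R\Gamma(\C^N,\mathcal E)$ is perfect.
\end{proof}

\begin{proof}[Proof of Theorem \ref{vanishing}]
For $P\in\Perf(R\text{ on }J)$, let $\Theta(P)$ be the complex $P\otimes^{\mathbf L}_{R,\mathrm{pr}^*}B$, regarded as a complex of $R$-modules through $\Psi^*$. The functor $\Theta$ is exact. By Lemma \ref{perfect} it sends the Koszul complex to a perfect complex. By Theorem \ref{known}(iv), it therefore takes all its values in $\Perf(R)$.

Multiplication by $t$ gives a natural cofiber sequence
\[
\Theta(P)\xrightarrow{\ t\ }\Theta(P)\longrightarrow P ,
\]
because $B/tB=R$ and $\Psi(x,0)=x$. By the additivity theorem, the inclusion $\Perf(R\text{ on }J)\to\Perf(R)$ induces the map $K(\Theta)-K(\Theta)=0$ on $K$-theory spectra.
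\end{proof}

\end{document}
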